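\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\title{On $p$-power freeness in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Lmin}{L_{\min}}
\newcommand{\Lmax}{L_{\max}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
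\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove the base point free theorem for log canonical pairs of any dimension over any field of characteristic $p>0$, without using resolution of singularities. We then prove Tanaka's $p$-power freeness conjecture for every klt pair that stays log canonical under small perturbations of the boundary. This includes every klt pair with a log resolution, and hence every klt threefold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,\Delta)$ be a klt pair and let $L$ be a nef Cartier divisor with $L-(K_X+\Delta)$ nef and big. In characteristic zero, every large multiple of $L$ is free by the theorem of Kawamata and Shokurov. In characteristic $p$ this can fail, because a fibre of the contraction defined by $L$ may carry $p$-torsion line bundles \cite{Tan1}. Tanaka conjectured that nothing worse happens.

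\begin{conj}[{\cite[Conjecture 1.5]{Tan}}]\label{c-main}
Over a field $k$ of characteristic $p>0$, consider a klt pair $(X,\Delta)$, a projective morphism $f:X\to Z$ with $Z$ quasi-projective, and an $f$-nef Cartier divisor $L$. If $L-(K_X+\Delta)$ is $f$-nef and $f$-big, then $L$ is {\em $p$-power $f$-free}: some $p^eL$ is $f$-free.
\end{conj}

The conjecture makes two assertions: $L$ is semi-ample, and no divisibility prime to $p$ is needed. Tanaka proved it for threefolds over perfect fields of characteristic $p>5$, except when $\dim Z=0$ and $L\equiv0$ \cite[Theorem 1.7]{Tan}. Under the same assumptions, all large multiples of $L$ are now known to be free \cite{Ber21,ABL22}. The excluded case is known for smooth weak Fano threefolds with $p>5$ \cite{KT}; see \cite{Jia} for threefolds of Fano type in large characteristic. These works rest on the three-dimensional minimal model program, which also supplies the semi-ampleness \cite{BW17}. For the cone theorem in dimension four, see \cite{Wal}.

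We treat both assertions with no restriction on the dimension, the characteristic or the field. The first holds even for log canonical pairs.

\begin{thm}[Theorem \ref{t-sa}]\label{i-sa}
Let $(X,\Delta)$ be a log canonical pair over a field of characteristic $p>0$, and let $f:X\to Z$ be a projective morphism with $Z$ quasi-projective. If $L$ is an $f$-nef Cartier divisor and $L-(K_X+\Delta)$ is $f$-ample, then $L$ is $f$-semi-ample.
\end{thm}

For the second assertion we need to be able to perturb the boundary.

\begin{thm}[Theorem \ref{t-pp}]\label{i-pp}
Conjecture \ref{c-main} holds whenever $(X,\Delta)$ has the following property.
\begin{enumerate}
\item[$(*)$] For every effective Cartier divisor $D$ on $X$, the pair $(X,\Delta+\epsilon D)$ is log canonical for some $\epsilon>0$.
\end{enumerate}
\end{thm}

A klt pair with a log resolution satisfies $(*)$. There is no need to resolve $D$, since a divisor of multiplicity at most one on a regular variety is log canonical. Together with \cite{CP19,CJS20}, this gives the following.

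\begin{cor}
Conjecture \ref{c-main} holds if $(X,\Delta)$ has a log resolution. In particular, it holds if $\dim X\leq3$, and it holds in every dimension if $X$ is regular and $\Delta$ has simple normal crossing support.
\end{cor}

\begin{rem}
We have not proved that every klt pair satisfies $(*)$, and this is all that separates Theorem \ref{i-pp} from the full conjecture. Resolution theorems in positive characteristic have recently been announced (see \cite{JS}). We do not use them.
\end{rem}

\subsection{Overviews of proofs}

Vanishing theorems are not available: a smooth Fano variety can have $H^1(X,\MO_X)\neq0$ \cite{WW}. We use Proposition \ref{p-key} in their place. It says that a multiplicative filtration which is compatible with the Cartier operator is dominated by a valuation of controlled log discrepancy. Measuring log discrepancies by the Cartier operator is an idea of Cascini--Musta\c t\u a--Schwede, developed by Canton \cite{Can}. The valuation is found by Berkovich's localisation argument \cite[\S1.2]{Brk90}.

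For Theorem \ref{i-sa}, we apply this to the sum of two valuations with disjoint centres, a construction familiar from K-stability (cf.\ \cite{XZ21}). This yields sections which vanish to high order at one centre but not at the other. It follows that the equivalence classes defined by $L$-trivial curves are closed and that $L$ is big transversally to them. Keel's theorem \cite{Kee99} then gives semi-ampleness.

For Theorem \ref{i-pp}, we show that an automorphism of prime order $\ell\neq p$ has a fixed point on a fibre of a log Fano contraction (Theorem \ref{t-fix}). We minimise a functional defined by basis type divisors (cf.\ \cite{FO18}) and obtain an invariant subvariety $V$ of the fibre. A second use of Proposition \ref{p-key} shows that some purely inseparable cover of $V$ has positive tangent sheaf. Jovinelly--Lehmann--Riedl \cite{JLR} construct such covers for globally $F$-regular varieties, building on work of Miyaoka, Ekedahl, Shen and Langer. We have no Frobenius splitting, and use a slope inequality in the style of Bost \cite{Bos01} instead. The fixed point is then found by degenerating curves, following the idea of \cite{GHS03,dJS03}.

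\section{Preliminaries}

\subsection{Notation}\label{ss-not}

\begin{enumerate}
\item We write $q=p^e$, and $\Fr$ for the absolute Frobenius morphism. In a pair $(X,\Delta)$, the scheme $X$ is normal and integral, $\Delta$ is an effective $\R$-divisor, and $K_X+\Delta$ is $\R$-Cartier. The terms klt and log canonical refer to all divisors over $X$.
\item Valuations are real and trivial on the ground field. We call $c\ord_E$ {\em divisorial} for any real $c\geq0$. Sections of a Cartier divisor $D$ are regarded as rational functions. If $v$ has a centre on $X$ and $s\in H^0(X,D)$, we set $|s|_v:=v(s)+v(D)\geq0$. The $\m_x$-adic order of the section $s$ at a closed point $x$ is $\ord_x(s)$.
\item {\em Izumi's inequality.} If $v$ is divisorial and $x$ lies in the closure of its centre, then $|s|_v\leq C\ord_x(s)$ with $C$ independent of $s$. When the centre is $x$, this is \cite{Ree89}. In general, take a regular alteration \cite{dJ96} carrying a divisor $E'$ over $v$, and a closed point $x'\in E'$ over $x$. Then $\ord_{E'}\leq\ord_{x'}$, and the first case applies to $\ord_{x'}$.
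\item {\em Descent.} Let $Y\to W$ be a proper surjection of noetherian $\F_p$-schemes and let $M$ be a line bundle on $W$. If the two pullbacks of $s\in H^0(Y,M)$ to $(Y\times_WY)_{\rm red}$ agree, then some $s^q$ descends to $W$ \cite[Theorem 4.1]{BS17}.
\item {\em Fujita vanishing} \cite[Theorem 1.5]{Klr03}. On a projective scheme over a noetherian ring, let $L$ be nef, $H$ ample and $\cF$ coherent. For $b\gg0$, we have $H^i(\cF(mL+bH))=0$ for all $i>0$ and $m\geq0$. Consequently $mL+bH$ is free for all $m\geq0$ when $b\gg0$.
\item {\em Fibrewise criteria.} For a projective morphism of noetherian $\F_p$-schemes, a line bundle is relatively semi-ample (resp.\ $p$-power free) if it is so on every fibre \cite[Theorem 1.1]{CT20} (resp.\ \cite[Theorem 1.2]{Tan}).
\end{enumerate}

\subsection{Log discrepancies of valuations}

Let $K$ be a function field of transcendence degree $n$ over a perfect field $k$, and let $\omega$ be a non-zero $n$-form. Let $\mathcal C$ be the Cartier operator and set $\varphi(f)=\varphi_\omega(f):=\mathcal C(f\omega)/\omega$. Then $\varphi$ is additive and $\varphi(g^pf)=g\varphi(f)$. For a valuation $v$ of $K$, define $\lambda(v,\omega)\in\R\cup\{\infty\}$ by
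\[
(q-1)\lambda(v,\omega)=\sup_{f\in K^\times}\bigl(v(f)-q\,v(\varphi^ef)\bigr).
\]
This does not depend on $e\geq1$. Indeed, replacing $f$ by $g^pf$ multiplies $\varphi(f)$ by $g$ and preserves $v(f)-pv(\varphi f)$, so the suprema for successive applications of $\varphi$ can be approached simultaneously. We record three properties.
\begin{enumerate}
\item[(a)] $\lambda(v,g\omega)=\lambda(v,\omega)+v(g)$.
\item[(b)] Let $x=(x_1,\dots,x_n)$ be a separating transcendence basis and let $\omega=\dlog x:=\bigwedge dx_i/x_i$. Then $\varphi^e(\sum_{0\leq I<q}f_I^qx^I)=f_0$. Hence $\lambda(v,\dlog x)\geq0$, with equality if the monomials $x^I$, $0\leq I<p$, are orthogonal over $K^p$. In particular, $\lambda(\ord_E,\omega)=1+\ord_E(\omega)$ for every $\omega$.
\item[(c)] If $K\subset K'$ and $\varphi_{\omega'}$ extends $\varphi_\omega$, then $\lambda(v|_K,\omega)\leq\lambda(v,\omega')$. This applies to finite separable extensions, to extensions of the perfect ground field, and to $K'=K(t)$ with $\omega'=\omega\wedge dt/t$.
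\end{enumerate}
For a pair $(X,\Delta)$ with function field $K$, we take $K_X=\dv(\omega)$. If $v$ has a centre on $X$, we set
\[
a(v):=\lambda(v,\omega)-v(K_X+\Delta).
\]
This is independent of $\omega$, and it is the usual log discrepancy if $v$ is divisorial.

A separating transcendence basis $x$ gives a Taylor homomorphism $\rho:K\to K[[T_1,\dots,T_n]]$ with $\rho(x_i)=x_i(1+T_i)$ and $\rho(f)(0)=f$. For $\gamma>0$, the Gauss valuation $v_\gamma(\sum c_JT^J):=\min(v(c_J)+\gamma|J|)$ is defined on the series whose terms have values tending to $\infty$, and on their quotients. The derivation $(1+T_i)\partial/\partial T_i$ lowers $v_\gamma$ by at most $\gamma$, and it corresponds to $x_i\partial/\partial x_i$. Since $\varphi_{\dlog x}(f)^p=\prod_i(1-(x_i\partial/\partial x_i)^{p-1})f$, we get
\begin{equation}\label{e-gauss}
\lambda(v_\gamma\circ\rho,\dlog x)\leq n\gamma
\end{equation}
whenever $v_\gamma\circ\rho$ is defined. The same holds for the $\overline K$-linear extension $\rho:K\otimes_k\overline K\to\overline K[[T]]$ when $k$ is algebraically closed.

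\begin{lem}\label{l-taylor}
Assume $\lambda(v,\omega)<\infty$ and let $\gamma>0$. Then $x$ can be chosen so that, for all $f\in K$, the coefficient of $T^J$ in $\rho(f)$ has value at least $v(f)-\gamma|J|/2$. In particular, $v_\gamma(\rho(f)-f)\geq v(f)+\gamma/2$.
\end{lem}

\begin{proof}
Every $K^p$-linear endomorphism of $K$ is a sum of maps $f\mapsto g\varphi(g'f)^p$, so it lowers values by a bounded amount. Take a tower $K^p=K_0\subset\dots\subset K_n=K$ of extensions of degree $p$, and a non-zero derivation $\partial_i$ of $K_i/K_{i-1}$. Fix $\eta>0$. Choose $x_i\in K_i$ such that $v(\partial_ix_i)-v(x_i)$ is within $\eta$ of its infimum. Then $\theta_i:=(x_i/\partial_ix_i)\partial_i$ lowers values by at most $\eta$, and $1-(\theta_i-j)^{p-1}$ is the projection of $K_i$ onto $K_{i-1}x_i^j$.

Hence each term of $f=\sum_{I<p}f_I^px^I$ has value at least $v(f)-np\eta$. By iteration, each term of $f=\sum_{I<q}f_I^qx^I$ has value at least $v(f)-qnp\eta$. We have
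\[
\rho(f)\equiv\sum_{I<q}f_I^qx^I(1+T)^I\mod(T_1^q,\dots,T_n^q).
\]
For $J\neq0$, apply this with $|J|<q\leq p|J|$, and take $\eta=\gamma/(2np^2)$.
\end{proof}

\begin{lem}\label{l-approx}
Assume that $\lambda(v,\omega)<\infty$ and that $v$ is trivial on an intermediate field $k_0$ of $K/k$. Let $S\subset K^\times$ be finite and let $\epsilon>0$. Then there is a divisorial valuation $v'$, trivial on $k_0$, with $\lambda(v',\omega)<\lambda(v,\omega)+\epsilon$, such that for each $y\in S$ the numbers $v'(y)$ and $v(y)$ have the same sign and differ by less than $\epsilon$.
\end{lem}

\begin{proof}
Take a small rational $\gamma>0$ and take $x$ as in Lemma \ref{l-taylor}. Write $\omega=u\dlog x$, so that $v(u)\leq\lambda(v,\omega)$. Enlarge $S$ so that it contains $u$, generators of $K$, and a transcendence basis of $k_0$.

For $y\in S$, let $P(x,Y)$ be its minimal equation over $k[x]$. For a polynomial truncation $y^\sharp$ of $\rho(y)$, write $P(x(1+T),y^\sharp+Y)=\sum c_jY^j$ with $c_j\in K[T]$. If $\mu>v(y)$ is large and then $y^\sharp$ is close enough to $\rho(y)$, we have
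\[
v_\gamma\Bigl(\frac{y^\sharp}{y}-1\Bigr)>0,\quad v_\gamma\Bigl(\frac{c_1}{c_1(0)}-1\Bigr)>0,\quad v_\gamma\Bigl(\frac{c_j}{c_1(0)}\Bigr)>(1-j)\mu\quad(j\neq1).
\]
These are finitely many strict inequalities. So they persist for any valuation $v_1$ that is close to $v$ on a suitable finite set $S'\supset S$. For such $v_1$, Hensel's lemma gives a convergent root $Y$ of Gauss value at least $\mu$ with $Y(0)=0$, and necessarily $y^\sharp+Y=\rho(y)$. Thus $v':=(v_1)_\gamma\circ\rho$ is defined on $K$, and $\rho(y)/y-1$ has positive Gauss value for $y\in S$. It follows that $v'=v_1$ on $S$, and that $v'$ is trivial on $k_0$ if $v_1$ is. By \eqref{e-gauss}, $\lambda(v',\omega)\leq v_1(u)+n\gamma$.

The vectors $(v_1(y))_{y\in S'}$, with $v_1$ trivial on $k_0$, form the support of a rational polyhedral fan \cite{BG84}. Choose a rational point $(m_y/m)_y$ of it, close to $(v(y))_y$ and with the same signs. It is realised by a $\Q$-valued divisorial $v_1$: use a prime divisor of the non-unit $t$ on the normalisation of $k_0[t,(yt^{-m_y})^{\pm1}]$. Then $(v_1)_\gamma$ is divisorial on $K(T)$, hence on its finite extension $K\cdot\rho(K)$, and hence on the subfield $\rho(K)$.
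\end{proof}

\subsection{Reduction to a closed fibre}

\begin{nota}\label{n-local}
Let $k$ be an uncountable algebraically closed field of characteristic $p$. Let $Z$ be the spectrum of the local ring at a closed point $z$ of a $k$-scheme of finite type. Let $(X,\Delta)$ be a pair, projective over $Z$, with function field $K$ of transcendence degree $n$ and reduced closed fibre $F$. We assume that $a(v)\geq0$ for every valuation $v$ with a centre on $X$. We sometimes impose the following stronger condition.
\begin{enumerate}
\item[(U)] For every effective Cartier divisor $D$ there is $\epsilon>0$ such that $a(v)\geq\epsilon v(D)$ for all such $v$.
\end{enumerate}
\end{nota}

\begin{lem}\label{l-poly}
Given a separating transcendence basis $x$ of $K$, there is an effective Cartier divisor $D_1$ such that $v(P)\leq b\,(a(v)+v(D_1))$ for every $v$ with a centre on $X$ and every non-zero $P\in k[x]$ of degree at most $b$, where $b\geq1$. The same $D_1$ works after any algebraically closed extension of $k$.
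\end{lem}

\begin{proof}
Let $j=\lfloor(q-1)/b\rfloor$ and let $x^I$ occur in $P^j$. For $\omega=\dlog x$, the element $\varphi^e(x^{-I}P^j)$ is a non-zero constant. So $jv(P)\leq v(x^I)+(q-1)\lambda(v,\omega)$. Letting $q\to\infty$, we see that it suffices to have $D_1\geq K_X+\Delta$ and $D_1\geq K_X+\Delta+\dv(x_i)$ for all $i$.
\end{proof}

\begin{lem}\label{l-red}
\begin{enumerate}
\item To prove Theorems \ref{i-sa} and \ref{i-pp}, we may assume that the ground field is finitely generated over $\F_p$ and that $L-(K_X+\Delta)$ is $f$-ample.
\item Let $(X_0,\Delta_0)$ be a log canonical pair over a finitely generated field $k_0$, projective over a quasi-projective $Z_0$, and let $z_0\in Z_0$ be any point. There is a faithfully flat morphism $Z\to\Spec\MO_{Z_0,z_0}$ such that every connected component of $X_0\times_{Z_0}Z$ is as in Notation \ref{n-local}. If $(X_0,\Delta_0)$ satisfies $(*)$, then these components satisfy {\rm(U)}.
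\end{enumerate}
\end{lem}

\begin{proof}
(1) Under $(*)$, write $L-(K_X+\Delta)$ as an $f$-ample divisor plus an effective divisor $E$, and replace $\Delta$ by $\Delta+\epsilon E$. For small $\epsilon$, convexity shows that $(*)$ is preserved.

All the data descend to a finitely generated field $k_0$. We check that log canonicity, and hence $(*)$, descends too. Let $Y_0\to X_0$ be a normal birational model and let $Y$ be the normalisation of $Y_0\times_{k_0}k$. The crepant boundary on $Y$ is the pullback of the one on $Y_0$ plus the conductor, which is effective. So a coefficient larger than one on $Y_0$ gives one on $Y$.

(2) By Lemma \ref{l-approx} over $\F_p$, we have $a(v)\geq0$ for all $v$ with a centre on $X_0$. Likewise, $(*)$ implies (U) on $X_0$. Spread out $X_0\to Z_0$ to schemes of finite type over $\F_p$. Base change to an uncountable algebraically closed field $k\supset k(z_0)$, and localise at the resulting closed point over $z_0$. By (c), the inequalities $a(v)\geq0$ persist, and so does (U) for divisors pulled back from $X_0$.

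For an arbitrary $D$, take a separable Noether normalisation $x$ of each affine chart of the model over $\F_p$. On that chart, the ideal of $D$ contains a non-zero polynomial in $x$. Now apply Lemma \ref{l-poly}, with $D_1$ pulled back from $X_0$.
\end{proof}

\section{Filtrations and the Cartier operator}

In this section, we use Notation \ref{n-local} and show how to pass from a filtration to a valuation. We shall apply this both to sections on $X$ and to their initial forms, so we work with an abstract system of sections.

\begin{dfn}\label{d-sys}
Let $\widetilde K$ be a function field over an algebraically closed field $k'\supset k$. Let $\widetilde\omega=\dlog\widetilde x$ for a separating transcendence basis $\widetilde x$, and let $\varphi=\varphi_{\widetilde\omega}$, so that $\varphi(1)=1$. A {\em system of sections} consists of $k'$-subspaces $R_D\subset\widetilde K$, indexed by the Cartier divisors $D$ on $X$, and an effective Cartier divisor $D_*$, with the following properties.
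\begin{enumerate}
\item $R_DR_{D'}\subset R_{D+D'}$. If $D\geq0$ then $1\in R_D$. If $H^0(X,D)\neq0$ then $R_D\neq0$.
\item The ring $\bigcup_DR_D$ has fraction field $\widetilde K$.
\item $\varphi^e(R_{D'})\subset R_D$ whenever $(D',D,e)$ is {\em admissible}, which means $qD-D'\geq(q-1)(K_X+\Delta)+D_*$.
\end{enumerate}
A {\em filtration of level} $\alpha\geq0$ is a collection of functions $w:R_D\to[0,\infty]$ such that $w(0)=\infty$, $w(s-t)\geq\min\{w(s),w(t)\}$, $w(st)\geq w(s)+w(t)$, and
\[
q\,w(\varphi^es)\geq w(s)-q\alpha\qquad(s\in R_{D'},\ \varphi^es\in R_D)
\]
for all admissible triples. The number $w(s)$ may depend on the degree $D$ in which $s$ is placed.
\end{dfn}

Given a system, choose a smooth $k'$-algebra $\MO\subset\bigcup R_D$ with fraction field $\widetilde K$ whose canonical module is generated by $\widetilde\omega$. Choose an ample effective Cartier divisor $D_0$ so large that $R_{D_0}$ contains generators of $\MO$ and $(0,D_0,e)$ is admissible for all $e$. We may take $D_0$ linearly equivalent to a multiple of any given ample divisor. We write $h$ for the element $1\in R_{D_0}$.

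\begin{prop}\label{p-key}
Let $w$ be a filtration of level $\alpha$, and let $g\in R_{D_g}$ satisfy $w(gh^2)<\infty$. Then there are a valuation $u$ of $\widetilde K/k'$ and a homomorphism $\chi:\Div(X)\to\R$ such that
\begin{enumerate}
\item $w(s)\leq u(s)+\chi(D)$ for all $s\in R_D$;
\item $\lambda(u,\widetilde\omega)\leq\alpha+\chi(K_X+\Delta)$;
\item $u(g)+\chi(D_g)\leq w(gh^2)+\alpha$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $\overline w(s):=\lim_jw(s^j)/j\geq w(s)$. This function satisfies the same inequalities as $w$ for sums and products (for sums, take $j=q$). It is homogeneous, that is, $\overline w(s^j)=j\overline w(s)$. For $s\in R_D$, the triple $(qD,D+D_0,e)$ is admissible and sends $s^q$ to $sh$. Hence $\overline w(s)\leq w(sh)+\alpha$. It follows that $\beta:=\overline w(gh)\leq w(gh^2)+\alpha$, and that
\begin{equation}\label{e-compat}
q\,\overline w(\varphi^es)\geq\overline w(s)-(q+1)\alpha
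\end{equation}
for $s\in R_{D'}$ whenever $(D'+D_0,D,e)$ is admissible.

Consider the homogeneous functions $w'\geq\overline w$ that satisfy the inequalities for sums and products, \eqref{e-compat}, and $w'(gh)=\beta$. By Zorn's lemma, we may choose a maximal one. If $w'(t)<\infty$, set
\[
w'_t(s):=\lim_j\bigl(w'(st^j)-jw'(t)\bigr),
\]
an increasing limit. Then $w'_t\geq w'$ is homogeneous and satisfies the inequalities for sums and products. It satisfies \eqref{e-compat} because $\varphi^e(st^{qj})=\varphi^e(s)t^j$. Maximality gives $w'_{gh}=w'$, so $w'(ghs)=\beta+w'(s)$ for all $s$. Therefore $w'_t(gh)=\beta$ for every $t$ as above, and maximality gives $w'_t=w'$. Thus $w'(st)=w'(s)+w'(t)$ for all $s,t$.

Suppose $w'(s)=\infty$ with $s\neq0$. After multiplying $s$ by non-zero elements, we may assume $s\in R_{jD_0}\cap\MO$. Since $\MO$ is strongly $F$-regular, $\varphi^e(st)=1$ for some $e\geq1$ and $t\in\MO$. Increasing $j$, we may assume $st\in R_{jD_0}$ and $w'(st)=\infty$. Then \eqref{e-compat} gives $w'(h^{j+2})=\infty$, contradicting $\beta<\infty$.

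So $w'$ is finite on non-zero elements. For $D\geq0$, let $\chi(D)$ be its value on $1\in R_D$, and extend $\chi$ linearly. Then $u(s):=w'(s)-\chi(D)$, for $s\in R_D$, is independent of $D$ and defines a valuation. Assertions (1) and (3) are clear.

For (2), choose Cartier divisors $B_e\geq(q-1)(K_X+\Delta)+D_*+D_0$ in a fixed finitely generated group, with $B_e/q\to K_X+\Delta$. Any $f\in\widetilde K$, after multiplication by a $q$-th power, lies in $R_{qD-B_e}$ for some $D$. So \eqref{e-compat} gives $(q-1)\lambda(u,\widetilde\omega)\leq\chi(B_e)+(q+1)\alpha$. Let $e\to\infty$.
\end{proof}

The {\em standard system over $k'$} is $R_D=H^0(X,D)\otimes_kk'$, where $\widetilde\omega=\omega=\dlog x$ and $D_*=0$. Its element $h$ can be chosen independently of $k'$.

\begin{cor}\label{c-key}
Let $w$ be a filtration of level $\alpha$ on the standard system over $k'$, and let $g\in R_{D_g}$ satisfy $w(gh^2)<\infty$. Then there are a valuation $v$ with a centre on $X_{k'}$ and a homomorphism $c:{\rm Pic}(X)\to\R$, non-negative on nef $\R$-divisors, such that
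\[
w(s)\leq|s|_v+c(D)\ \ (s\in R_D),\qquad a(v)\leq\alpha+c(K_X+\Delta),
\]
and $c(D_g)\leq w(gh^2)+\alpha$.
\end{cor}

\begin{proof}
Take $v=u$. It is non-negative on $R_0$, so it has a centre. Set $c(D):=\chi(D)-v(D)$. If $D$ is free, some section has $|s|_v=0$, so $c(D)\geq0$. Hence $c$ vanishes on principal divisors and is non-negative on nef ones.
\end{proof}

\begin{ex}\label{e-sum}
By the definition of $a(v)$, the function $|\cdot|_v$ is a filtration of level $a(v)$ on the standard system if $a(v)<\infty$. The {\em sum} of two such valuations $v_1,v_2$ is
\[
w(s):=\sup_{s=\sum s_j}\ \min_j\bigl(|s_j|_{v_1}+|s_j|_{v_2}\bigr).
\]
It is a filtration of level $a(v_1)+a(v_2)$. If $w(s)>2M$, then $s=s'+s''$ with $|s'|_{v_1}\geq M$ and $|s''|_{v_2}\geq M$.
\end{ex}

\section{Semi-ampleness}

The goal of this section is Theorem \ref{t-sa}. We use Notation \ref{n-local}. Let $L$ be a nef Cartier divisor such that $A:=L-(K_X+\Delta)$ is ample. Fix a very ample divisor $H$ and an integer $r>0$ such that $rA-4H$ is ample.

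A closed subset $N\subset F$ is {\em null} if $L|_N\equiv0$. The {\em class} $[x]$ of a closed point $x\in F$ is the union of the connected null subsets containing $x$.

\subsection{Separating null subsets}

\begin{lem}\label{l-prop}
If $[x]=[y]$, there is a constant $C$ such that $\ord_x(s)\leq C(\ord_y(s)+b)$ for all $m,b\geq0$ and all $s\in H^0(X,mL+bH)$.
\end{lem}

\begin{proof}
We may assume that $x$ and $y$ lie on an irreducible null curve. Choose a regular alteration of $X$ containing a smooth curve $\Gamma$ over this curve, and points $x',y'\in\Gamma$ over $x,y$. Let $j$ be the order of $s\neq0$ along $\Gamma$. Its leading form is a non-zero section of ${\rm Sym}^j(N_\Gamma^\vee)$ twisted by a line bundle of degree $bH\cdot\Gamma$. Such a section vanishes to order $O(j+b)$ at $x'$. Thus $\ord_x(s)\leq\ord_{x'}(s)=O(j+b)$. Finally, $j\leq\ord_{y'}(s)=O(\ord_y(s))$ by Izumi's inequality.
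\end{proof}

\begin{lem}\label{l-zero}
Fix $x\in F$ and $M>0$. The common zero set of all $s\in H^0(X,mL+bH)$ with $m\geq0$, $b>0$ and $\ord_x(s)>Mb$ is null.
\end{lem}

\begin{proof}
The sections in $\m_z^jH^0(X,H)$, $j>M$, show that this set lies in $F$. Let $\Gamma\subset F$ be a curve with $L\cdot\Gamma>0$. Fix $b$ such that $H^0(X,mL+bH)\to H^0(\Gamma,mL+bH)$ is surjective for all $m\geq0$. The dimension of the target tends to $\infty$ with $m$, whereas $\ord_x(s)>Mb$ imposes a bounded number of conditions. So one of our sections does not vanish on $\Gamma$.
\end{proof}

An ideal $\q\subset\MO_X$ is {\em isolating of type $(m,b)$}, where $m\geq0$ and $b>0$, if its zero set $N(\q)$ is connected and null, $\q(mL+bH)$ is globally generated, and $v(\q)>rb\,a(v)$ for some divisorial $v$.

\begin{lem}\label{l-fam}
There is an algebraic family of isolating ideals, parametrised by a $k$-scheme of finite type and involving finitely many types, whose zero sets cover $F$.
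\end{lem}

\begin{proof}
Fix $y\in F$, a divisorial $v_0$ with $v_0(\m_y)\geq1$, and $M>2r\,a(v_0)$. Finitely many sections cut out the null set of Lemma \ref{l-zero} for $(y,M)$. Taking powers, we may assume that they have the same $b$. Let $m$ be the largest of their coefficients of $L$. If they are all zero, take $\q=0$.

Otherwise they generate an ideal $\q_1\q_2$, where $N(\q_1)$ is the connected component through $y$ and $N(\q_2)$ is disjoint from it. Let $E_i$ be the divisor defined by $\q_i$ on the blowup. Then $mL+bH-E_1-E_2$ is nef. As $E_1\cap E_2=\emptyset$, so is $mL+bH-E_1$. Hence $mL+2bH-E_1$ is ample on the blowup of $\q_1$. Since $v_0(\q_1)>Mb$, the ideal $\q=\q_1^j$ is isolating of type $(jm,2jb)$ for $j\gg0$.

Let $k_1\subset k$ be a countable algebraically closed field over which $X,\Delta,L,H$ and $z$ are defined. Spread out $y$, $\q$ and a model carrying $v_0$ over a $k_1$-variety. After shrinking, we get a family of isolating ideals whose zero sets cover a dense open subset of the closure of $y$ over $k_1$. We conclude by noetherian induction.
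\end{proof}

Fix such a family, call its ideals {\em members}, and choose $\mu$ with $m/b\leq\mu$ for all their types.

\begin{prop}\label{p-sep}
Let $\q_1$ be a member and let $x_1\in N(\q_1)$. There is $\delta>0$ with the following property. If $\q_2$ is a member with $N(\q_1)\cap N(\q_2)=\emptyset$ and $x_2\in N(\q_2)$, then there are $b>0$ and sections $s_m\in H^0(X,mL+bH)$, for $m\gg0$, such that $\ord_{x_1}(s_m)\geq\delta m$ and $\ord_{x_2}(s_m)$ is bounded.
\end{prop}

\begin{proof}
Let $(m_i,b_i)$ be the type of $\q_i$. Let $t_i$ be the infimum of $a(v)/v(\q_i)$ over all $v$ with $v(\q_i)>0$. Then $0\leq t_ib_i<1/r$. By Lemma \ref{l-approx}, there is a divisorial $v_i$, depending only on $\q_i$, with
\[
v_i(\q_i)=b_i,\qquad a(v_i)\leq t_ib_i+\frac1{2r}.
\]
By Lemma \ref{l-prop}, we may assume that $x_i$ lies in the closure of the centre of $v_i$. Let $w$ be the sum of $v_1$ and $v_2$, of level $\alpha=a(v_1)+a(v_2)$. Fix $b'$ such that every $mL+b'H$ is free, and take $g_m\in H^0(X,mL+b'H)$ not vanishing at $x_2$. We claim that
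\begin{equation}\label{e-sep}
w(g_mh^2)\geq\frac m{4\mu+r}-\alpha.
\end{equation}

We may assume that the left side is finite. Take $(v,c)$ as in Corollary \ref{c-key} for $g=g_m$, and set $\beta:=\mu c(L)+c(H)$. The generators of $\q_i(m_iL+b_iH)$ have $w\geq b_i$, so $v(\q_i)\geq b_i(1-\beta)$. As the zero sets are disjoint, one of the $v(\q_i)$ is zero. This gives $\beta\geq1$ and
\[
a(v)\geq t_1v(\q_1)+t_2v(\q_2)\geq t_1b_1+t_2b_2-\frac{2\beta}r.
\]
On the other hand,
\[
a(v)\leq\alpha+c(L)-c(A)\leq t_1b_1+t_2b_2+\frac1r+c(L)-\frac4rc(H).
\]
Substituting $c(H)=\beta-\mu c(L)$, we get $(4\mu+r)c(L)\geq2\beta-1\geq1$. Now \eqref{e-sep} follows from $c(mL+b'H)\leq w(g_mh^2)+\alpha$.

For $m\gg0$ we can thus write $g_mh^2=s_m+s'_m$, with $|s_m|_{v_1}$ and $|s'_m|_{v_2}$ at least $m/(12\mu+3r)$. By Izumi's inequality, $\ord_{x_1}(s_m)\geq\delta m$ with $\delta$ independent of $\q_2$, and $\ord_{x_2}(s'_m)\to\infty$. The latter gives $\ord_{x_2}(s_m)=\ord_{x_2}(h^2)$ for $m\gg0$.
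\end{proof}

\subsection{Structure of the classes}

\begin{prop}\label{p-class}
Let $x\in F$ be a closed point.
\begin{enumerate}
\item The class $[x]$ is closed and null.
\item If $V\subset F$ is a subvariety and $x$ is an isolated point of $V\cap[x]$, then $L|_V$ is big.
\item $L|_{[x]}$ is torsion.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a member $\q_1$ with $x\in N(\q_1)$.

(1) By Proposition \ref{p-sep} and Lemma \ref{l-prop}, $[x]$ is the union of the zero sets of members that meet $N(\q_1)$. So it is constructible. Let $V$ be an irreducible component of its closure. Choose $y\in V\cap[x]$ generic over a countable algebraically closed field $k_2$ over which all the data, including $x$ and $V$, are defined. By Lemma \ref{l-prop}, there is $M$ such that all sections with $\ord_x(s)>Mb$ vanish at $y$. This set of sections is stable under ${\rm Aut}(k/k_2)$, so they all vanish on $V$. By Lemma \ref{l-zero}, $V$ is null. Hence the closure of $[x]$ is connected and null, and therefore equals $[x]$.

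(2) Take $\delta$ as in Proposition \ref{p-sep} for $(\q_1,x)$. Let $\Gamma\subset V$ be a curve through $x$ and pick $x_2\in\Gamma\setminus[x]$. Any member vanishing at $x_2$ has zero set disjoint from $N(\q_1)$, so we obtain sections $s_m$. Let $E$ be a divisor over $X$ with centre $\Gamma$, and let $\mathfrak a_j$ be its valuation ideals. By Izumi's inequality at $x_2$, infinitely many $s_m$ have the same order $j$ along $E$.

These give non-zero sections of $\cG(mL+bH)$, where $\cG=\mathfrak a_j/\mathfrak a_{j+1}$ is a torsion-free $\MO_\Gamma$-module. By the Artin--Rees lemma, they lie in $\m_x^{\delta m-O(1)}\cG$. Embedding $\cG$ in a sum of line bundles, we get $mL\cdot\Gamma+O(1)\geq\delta m\mult_x\Gamma$. So the Seshadri constant of $L|_V$ at $x$ is at least $\delta$, and $L|_V$ is big.

(3) Let $\pi:P=\PP(\MO_X\oplus\MO_X(L))\to X$, with the disjoint sections $\Sigma_0$ and $\Sigma_\infty\sim\Sigma_0+\pi^*L$. By (c), the pair $(P,\pi^*\Delta+\Sigma_0+\Sigma_\infty)$ is as in Notation \ref{n-local}, and hence so is $(P,\pi^*\Delta+\Sigma_0)$. The divisor $L_P:=\Sigma_\infty+\pi^*L$ is nef, and
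\[
L_P-(K_P+\pi^*\Delta+\Sigma_0)\sim_\R2\Sigma_\infty+\pi^*A
\]
is ample. So (1) and (2) apply to $L_P$.

Let $N=[x]$, and let $N'$ be the $L_P$-class of a point over $x$ outside $\Sigma_0\cup\Sigma_\infty$. Then $\pi(N')\subset N$. Over $N$ we have $L_P\equiv\Sigma_0\equiv\Sigma_\infty$, so $N'$ misses both sections and is finite over $N$. If a curve $\Gamma\subset N$ meets $\pi(N')$, then $N'\cap\pi^{-1}(\Gamma)$ contains a curve by (2), since $L_P$ is not big on $\pi^{-1}(\Gamma)$. As $N$ is connected, $\pi(N')=N$.

The group $k^\times$ acts on $P$ and permutes the classes. The stabiliser of $N'$ is finite, say of order $d$, and it acts transitively on the fibres of $N'\to N$. So the image of $N'$ under the fibrewise $d$-th power map is universally homeomorphic to $N$. On this image $dL$ is trivial, and $L|_N$ is torsion by descent.
\end{proof}

\subsection{The base point free theorem}

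\begin{thm}\label{t-sa}
Let $(X,\Delta)$ be a log canonical pair over a field of characteristic $p>0$, and let $f:X\to Z$ be a projective morphism with $Z$ quasi-projective. If $L$ is an $f$-nef Cartier divisor and $L-(K_X+\Delta)$ is $f$-ample, then $L$ is $f$-semi-ample.
\end{thm}

\begin{proof}
By Lemma \ref{l-red} and the fibrewise criterion, it suffices to show that $L|_F$ is semi-ample in the setting of this section. We prove by noetherian induction that $L|_W$ is semi-ample for every closed union of classes $W\subset F$. Let $k_1\subset k$ be a countable algebraically closed field over which all the data, including $W$, are defined.

\setcounter{step}{0}
\begin{step}
There is a family of connected null subschemes of $W$ whose generic fibre is a class that meets no other fibre.
\end{step}

For $y\in W$, let $t(y)$ be the point of ${\rm Hilb}(W)$ given by the reduced scheme $[y]$, and let $T(y)$ be its closure over $k_1$. Write $U_{t'}$ for the subscheme with Hilbert point $t'$. The group ${\rm Aut}(k/k_1)$ permutes the classes. Hence $\dim T(y)\leq\dim W$, and $U_{t'}$ is a class if $t'\in T(y)$ is generic over $k_1$. For every $t'\in T(y)$, the scheme $U_{t'}$ is connected by specialisation. It is also null: $\chi(U_{t'},mL+bH)$ is independent of $m$, and by Fujita vanishing this bounds $h^0(\Gamma,mL+bH)$ for any curve $\Gamma\subset U_{t'}$ when $b\gg0$.

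Choose $x\in W$ such that $T:=T(x)$ has maximal dimension, and set $t:=t(x)$. We claim:
\begin{enumerate}
\item[$(\dagger)$] if $t'\in T(y)$ and $U_{t'}$ meets $[x]$, then $t'=t$ and $T(y)=T$.
\end{enumerate}
Indeed, an automorphism of $k/k_1$ that fixes $t'$ preserves $[x]$, so $t$ is algebraic over $k_1(t')$. By maximality, $t'$ is generic in $T(y)$. Thus $U_{t'}$ is a class, and it equals $[x]$.

\begin{step}
Let $U\to T$ be the universal family and let $u:U\to W$ be the projection. A positive multiple of $u^*L$ is the pullback of a nef and big line bundle $L_T$ on $T$.
\end{step}

By Proposition \ref{p-class}(3), $u^*L$ is torsion on all geometric fibres of the $k_1$-model of $U\to T$. These fibres are connected, so the fibrewise criterion gives $L_T$. Take a subvariety $V\subset U$, defined over $k_1$, which is generically finite and surjective over $T$. By $(\dagger)$, $V\cap u^{-1}([x])$ is finite and non-empty. So $V\to u(V)$ is generically finite, and $L|_{u(V)}$ is big by Proposition \ref{p-class}(2). Hence $L_T$ is big.

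\begin{step}
$L|_W$ is semi-ample.
\end{step}

Finitely many families $T(y)$ sweep out $W$. Let $W_1$ be the closed set swept out by those different from $T$. By $(\dagger)$, there is a proper closed subset $T_1\subset T$ that contains every $t'$ for which $U_{t'}$ meets $W_1$ or another fibre of $U\to T$. Enlarge $T_1$ so that it contains Keel's exceptional locus $\mathbb E(L_T)$, and set $W':=W_1\cup u(U_{T_1})$. Then $u^{-1}(W')=U_{T_1}$ as sets, and $u$ is bijective over $W\setminus W'$. A null curve that meets $W\setminus W'$ lifts to $U$, and its image in $T$ is a point because $\mathbb E(L_T)\subset T_1$. So $W'\subsetneq W$ is a union of classes, and $L|_{W'}$ is semi-ample by induction.

In what follows, we replace sections by powers when necessary. A section of a multiple of $L|_{W'}$ pulls back to $U_{T_1}$ and descends to $T_1$. Hence $L_T|_{T_1}$ is semi-ample, and so is $L_T$ by Keel's theorem \cite[Theorem 0.2]{Kee99}. The set $T_1$ is a union of fibres of the contraction defined by $L_T$. So by descent and Serre vanishing, our section extends from $T_1$ to $T$. Together with the original section, it descends along $U\sqcup W'\to W$. Thus $L|_W$ has no stable base point on $W'$.

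For each point of $T\setminus T_1$, some section of a multiple of $L_T$ vanishes on $T_1$ but not at that point. Gluing it to zero on $W'$ shows that there is no stable base point on $W\setminus W'$ either.
\end{proof}

\section{Purely inseparable covers}

This section gives a criterion for the existence of fixed points (Propositions \ref{p-cover} and \ref{p-ghs}). Let $Y$ be a normal projective variety of dimension $d\geq1$ over an algebraically closed field $k$ of characteristic $p$, with function field $K$ and an ample divisor $H$.

\subsection{Slopes}

A {\em cover} is the normalisation in a finite purely inseparable extension. We consider coherent sheaves modulo torsion and outside codimension two. Degrees and slopes are taken with respect to $H$, normalised to be invariant under pullback to covers. On a large enough cover, the Harder--Narasimhan filtration of a sheaf $\cE$ has strongly semistable quotients (apply \cite[Theorem 2.7]{Lan04} on an alteration). We call it the {\em strong filtration}, call its slopes the {\em strong slopes}, and denote the extreme ones by $\Lmin(\cE)$ and $\Lmax(\cE)$.

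A non-zero map $\cE\to\cF$ forces $\Lmin(\cE)\leq\Lmax(\cF)$. Strong slopes add under tensor products. A homogeneous polynomial functor of degree $j$, applied to $\cE$, has strong slopes in $[j\Lmin(\cE),j\Lmax(\cE)]$. For these facts see \cite{RR84} and \cite[\S6]{Lan04}.

\begin{dfn}
\begin{enumerate}
\item A non-zero section $s\in H^0(Y,jH)$ is {\em positive} if there is $\theta>0$ such that, for every $e\geq0$, the element $s$ lies in the generic fibre of a subsheaf $\cE\subset\Fr^e_*\MO_Y(jH)$ with $\Lmin(\cE)\geq\theta/q$. A non-zero multiple of a positive section is positive.
\item A cover $Y'\to Y$ has {\em defect at most} $\epsilon\geq0$ if the following holds. For every cover $Y_1\to Y$, with compositum $\pi:Y'_1\to Y_1$, and every sheaf $\cE$ on $Y'_1$, we have $\Lmin(\pi_*\cE)\geq\Lmin(\cE)-\epsilon$.
\end{enumerate}
\end{dfn}

The defect does not increase under base change to a cover. It is subadditive in towers, and hence for composita.

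\begin{lem}\label{l-defect}
Let $\pi:Y'\to Y$ be a cover of degree $m>1$.
\begin{enumerate}
\item If $\Lmin(\Omega_{Y'/Y})\geq-\eta$ with $\eta\geq0$, then the defect is at most $m\eta$.
\item If the defect is at most $\epsilon$, then $\Lmin(\Omega_{Y'/Y})\geq-\epsilon$ and $\deg K_{Y'}\leq\deg K_Y+2\epsilon$.
\item If $\Lmin(\Omega_{Y'/Y})\geq\beta>0$, then $\deg K_{Y'}\leq\deg K_Y-\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $I$ be the ideal of the diagonal in $Y'\times_YY'$; generically $I^m=0$. The $j$-th graded piece of the $I$-adic filtration of $\pi^*\pi_*\cE$ is a quotient of $\cE\otimes{\rm Sym}^j\Omega_{Y'/Y}$. This proves (1), since its hypothesis is stable under base change. The sheaf $\Omega_{Y'/Y}$ is a quotient of $I$, which is a direct summand of $\pi^*\pi_*\MO_{Y'}$. Duality $\pi_*\omega_{Y'/Y}=(\pi_*\MO_{Y'})^\vee$ gives $\deg K_{Y'}-\deg K_Y=-2\mu(\pi_*\MO_{Y'})$. These two facts prove (2). In (3), the filtration gives $\mu(\pi_*\MO_{Y'})\geq\beta(m-1)/m\geq\beta/2$.
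\end{proof}

\begin{prop}\label{p-cover}
Let a finite group $G$ act on $Y$, preserving $H$. If $Y$ has no positive section, then there is a $G$-equivariant cover $Y'\to Y$ with $\Lmin(T_{Y'})>0$.
\end{prop}

\begin{proof}
Call a subfield of the perfect closure of $K$ {\em good} if it is the union of the function fields of a tower of covers whose defects over $Y$ tend to zero. By a diagonal argument, a compositum of countably many good fields is good. As each $K^{1/q}$ is finite over $K$, there is a largest good field $K_\infty$. Write $K_\infty=\bigcup K_i$ for such a tower $Y_i$, with defects $\epsilon_i\to0$. Taking composita of translates, we may assume that $G$ acts on each $Y_i$.

By Lemma \ref{l-defect}(2), the strong slopes of $\Omega_{Y_i}$ are bounded below and their sum is bounded above. Passing to a subsequence, we may assume that all $d$ of them converge. Let $\cN_i$ be the step of the strong filtration made of the slopes with non-negative limit. Then, for some $\beta>0$ and all large $i$,
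\[
\Lmin(\cN_i)\geq-o(1),\qquad\Lmax(\Omega_{Y_i}/\cN_i)\leq-2\beta.
\]
If $\cN_i=0$, we are done. We assume $\cN_i\neq0$ and construct a positive section.

\setcounter{step}{0}
\begin{step}
For large $i$, the subsheaf $\cN_i$ is defined on $Y_i$ itself.
\end{step}

Let $Y'_i\to Y_i$ be the smallest cover on which it is defined. Its function field is generated by the Grassmann coordinates of $\cN_i$. So there is a generically surjective map $\mathcal Hom(\Omega_{Y_i}/\cN_i,\cN_i)\to\Omega_{Y'_i/Y_i}$. If $Y'_i\neq Y_i$, then $\Lmin(\Omega_{Y'_i/Y_i})\geq\beta$, and $Y'_i\to Y_i$ has defect zero. By maximality of $K_\infty$, the cover $Y_j$ dominates $Y'_i$ for $j\gg i$, with defect at most $\epsilon_j$. Lemma \ref{l-defect} gives $\deg K_{Y_j}\leq\deg K_{Y_i}-\beta+2\epsilon_j$. For large $i$, this contradicts the convergence of $\deg K_{Y_i}$.

\begin{step}
For large $i$, the image of $\cN_i$ in $\Omega_{K_\infty}$ is zero.
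\end{step}

The annihilator $\mathcal P_i\subset T_{Y_i}$ of $\cN_i$ has strong slopes at least $2\beta$, while those of $T_{Y_i}/\mathcal P_i$ are at most $o(1)$. So the bracket $\wedge^2\mathcal P_i\to T_{Y_i}/\mathcal P_i$ and the $p$-th power map $\Fr^*\mathcal P_i\to T_{Y_i}/\mathcal P_i$ vanish, and $\mathcal P_i$ is a $p$-closed foliation. Let $M_i=\{f\in K_i\mid df\in\cN_i\}$ be its field of constants. By \cite{Eke87}, $dM_i$ spans $\cN_i$ generically, and the relative cotangent sheaf of the cover $M_i^{1/p}/K_i$ has Frobenius pullback $\cN_i$. By Lemma \ref{l-defect}(1), the defect of $M_i^{1/p}$ over $K$ tends to zero.

Comparing slopes, we see that $\cN_i$ maps into $\cN_j$ for $j\geq i\gg0$. So $M_i\subset M_j$, and $\bigcup M_i^{1/p}$ is good. Hence $M_i\subset K_\infty^p$, as required.

\begin{step}
$\bigcap_eK_\infty^q\neq k$.
\end{step}

Let $y_1,\dots,y_s$ be a $p$-basis of $K_\infty$. By Step 2, $s<d$. For large $i$, let $\mathcal J_i\subset\Omega_{Y_i}$ be the saturated subsheaf spanned by the $dy_j$. It meets $\cN_i$ trivially by Step 2, so $\Lmax(\mathcal J_i)\leq-2\beta$.

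Suppose $\bigcap_eK_\infty^q=k$. Fix $b>0$ and let $R_b=H^0(Y,bH)\subset K$. The $K_\infty^q$-linear relations among a basis of $R_b$ span a decreasing sequence of $K_\infty$-subspaces. Its stable value is defined over every $K_\infty^q$, hence over $k$, and so it is zero. Fix $e$ for which there are no relations, and take $i$ so large that $R_b\subset K_i^q[y]$. Then
\[
R_b\otimes_k\MO_{Y_i}\to\Fr^{e*}\Fr^e_*\MO_{Y_i}(bH)
\]
is injective. Filter the target by powers of the ideal of the diagonal. The $j$-th induced graded piece of the source lies in the $j$-th symmetric power of $\mathcal J_i$, truncated by $q$-th powers and twisted by $bH$. Let $r_j$ be its rank. Since the source has degree zero,
\[
0\leq\sum_jr_j(b\deg H-2\beta j),\qquad\sum_{j<m}r_j\leq m^{d-1}\quad(m\geq1).
\]
Now $\sum r_j=\dim R_b$ grows like $b^d$. So for any fixed $M$ and $b\gg0$, at least half of the total rank lies in degrees $j\geq Mb$. This is absurd when $\beta M>\deg H$.

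\begin{step}
$Y$ has a positive section.
\end{step}

By Step 3, there is a non-constant $f\in K$ with $f^{1/q}\in K_\infty$ for all $e$. Let $D$ be its polar divisor. Take $\omega=\dlog x$ on $Y$ and an effective divisor $D'\geq\dv(\omega)$. Given $e$, choose $\pi:Y_i\to Y$ with $f^{1/q}\in K_i$ and $\epsilon_i\leq\deg D/2q$. Then $\pi^*D/q$ is an integral divisor, and $\pi_*\MO_{Y_i}(\pi^*D/q)$ has $\Lmin\geq\deg D/2q$. For $e'\gg e$, the rule $g\mapsto\varphi^{e'-e}(g^{p^{e'}})$ defines an $\MO_Y$-linear map from this sheaf to $\Fr^e_*\MO_Y(D+D')$ that sends $1$ to $1$. Hence any non-zero section of $jH-D-D'$ is positive as a section of $jH$.
\end{proof}

\subsection{Fixed points}

\begin{prop}\label{p-ghs}
Let a group $G$ of prime order $\ell\neq p$ act on $Y$, preserving $H$. If $\Lmin(T_Y)>0$, then $G$ has a fixed point.
\end{prop}

\begin{proof}
If $d=1$, then $Y=\PP^1$. So let $d\geq2$, and suppose that $G$ acts freely. Then $Y_0:=Y/G$ also has $\Lmin(T_{Y_0})>0$.

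We first find a curve on which $T_{Y_0}$ is ample. Take a finite morphism $g:Y_0\to\PP^d$ given by a multiple of the polarisation, and set $\cF:=g_*\Fr^{e*}T_{Y_0}$. Its rank $m$ is independent of $e$. Semistable sheaves on $\PP^d$ are strongly semistable \cite{MR83}, so duality for $g$ shows that $\mu_{\min}(\cF)\to\infty$ with $e$. Fix $e$ with $\mu_{\min}(\cF)>m$. By \cite{MR82}, $\mu_{\min}(\cF|_\Gamma)>m\deg\Gamma$ for the generic complete intersection curve $\Gamma$ of suitable large degrees.

The curve $\Gamma$ is a localisation of the incidence variety $\mathcal I$, and $T_{\mathcal I}(1)|_\Gamma$ is nef, because the syzygies among forms of a given degree are generated by linear ones. Consider a step $\cN\subset\Fr^{j*}\cF|_\Gamma$ of the strong filtration, with $j$ minimal. If $j\geq1$, Cartier descent gives a non-zero map $T_{\mathcal I}|_\Gamma\to\mathcal Hom(\cN,\Fr^{j*}\cF|_\Gamma/\cN)$ (cf.\ \cite[\S2]{Lan04}). So the gap between the slopes at this step is at most $\deg\Gamma$. Steps with a larger gap thus descend to $\cF|_\Gamma$. This gives
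\[
\Lmin(\cF|_\Gamma)\geq\mu_{\min}(\cF|_\Gamma)-m\deg\Gamma>0.
\]
Hence $\cF$ is ample on a general such curve. Let $C$ be the normalisation of its reduced preimage in $Y_0$. By Bertini's theorem, $C$ is irreducible, maps to the smooth locus, and has connected preimage in $Y$. We may assume that its genus $g(C)$ is at least two. As $\Fr^{e*}T_{Y_0}$ is a quotient of $g^*\cF$, the bundle $T_{Y_0}|_C$ is ample. Composing with a $k$-linear Frobenius morphism, we may assume $H^1(C,T_{Y_0}|_C)=0$.

The morphism $C\to Y_0$ now follows every small deformation of $C$. The moduli stack of connected \'etale $G$-covers of smooth curves of genus $g(C)$ is irreducible \cite[\S5]{DM69}. So a general such cover has a $G$-equivariant morphism to $Y$.

Take a $G$-cover of a curve of genus $g(C)-1$, branched at exactly two points with opposite characters, and glue the two ramification points. The resulting nodal curve $B$ is an admissible $G$-cover, so it is a limit of general \'etale $G$-covers \cite{ACV03}. Thus there is a $G$-equivariant smoothing of $B$ over a discrete valuation ring whose generic fibre maps equivariantly to $Y$. This map extends over the generic point of $B$. We get an equivariant morphism from the normalisation of $B$ to $Y$. The image of a ramification point is fixed, a contradiction.
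\end{proof}

\section{$p$-power freeness}

We now prove the fixed point theorem for log Fano contractions, and deduce Theorem \ref{i-pp} from it.

\begin{thm}\label{t-fix}
In Notation \ref{n-local}, assume that {\rm(U)} holds, that $A:=-(K_X+\Delta)$ is ample, and that $F$ is connected. Let a group $G$ of prime order $\ell\neq p$ act compatibly on $(X,\Delta)$ and $Z$ over $k$. Then $G$ has a fixed point on $F$.
\end{thm}

\begin{proof}
We may assume $n\geq1$. Choose a $G$-invariant separating transcendence basis of $K$, and a $G$-invariant effective very ample divisor $H$ such that $H^0(X,H)$ contains it. Let $U_b\subset H^0(X,bH)$ be the space of polynomials of degree at most $b$ in this basis. Its dimension is $N=\binom{b+n}n$. By Lemma \ref{l-poly}, (U) and (c), there is $\delta>0$ such that $A-2\delta H$ is ample and $\delta|s|_v\leq b\,a(v)/2$ for all $b\geq1$, all $v$ and all non-zero $s\in U_b$, over every algebraically closed extension of $k$. Fix an integer $M>4n/\delta$, and then $b$ with $(Mb)^{n-1}\leq N/2$.

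Consider an algebraically closed extension $k'/k$, a valuation $v$ with a centre on $X_{k'}$ such that $v(\m_z)\geq1$, and a basis $s=(s_1,\dots,s_N)$ of $U_b\otimes k'$. Set
\[
\Phi(v,s):=a(v)-\frac\delta{bN}\sum_i|s_i|_v\ \geq\ \frac{a(v)}2.
\]
Let $\Phi_0$ be the infimum of $\Phi$ over all $(k',v,s)$. Suppose that $w$ is a filtration of level $\alpha$ on the standard system over $k'$, with $w(\m_z)\geq1$ and $w(h^2)<\infty$. Then Corollary \ref{c-key} gives $(v,c)$ with $v(\m_z)\geq1$. Since $c(A)\geq2\delta c(H)$, every basis $s$ satisfies
\begin{equation}\label{e-phi}
\Phi_0\leq\Phi(v,s)\leq\alpha-\frac\delta{bN}\sum_iw(s_i)-\delta c(H).
\end{equation}

\setcounter{step}{0}
\begin{step}
The infimum $\Phi_0$ is attained.
\end{step}

Take a minimising sequence $(k_j,v_j,s^{(j)})$. The numbers $a(v_j)$ are bounded, and so are the $|h|_{v_j}$ by (U). Let $k'$ be a non-principal ultraproduct of the $k_j$. The $s^{(j)}$ define a basis over $k'$. The ultralimit of the functions $|\cdot|_{v_j}$ is a filtration of level $\lim a(v_j)$ over $k'$. Apply \eqref{e-phi}.

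\begin{step}
If $(v,s)$ attains $\Phi_0$, then $v$ is an Abhyankar valuation.
\end{step}

We may assume that $v$ is defined over $k$. Since $s$ maximises $\sum v(s_i)$, the initial forms $\ini(s_i)\in\gr_vK$ are linearly independent. Suppose that $v$ is not Abhyankar. Then they generate a graded domain of dimension at most $n-1$. Invert a homogeneous element to get a smooth graded $k$-algebra $B\subset\gr_vK$.

Extend $v$ to $\overline K$, with valuation ring $\MO_v$ and residue field $k'$. Let $\mathfrak J$ be the kernel of $B\otimes_k\gr_v\overline K\to\gr_v\overline K$. Since $B$ is smooth, the quotient by $\mathfrak J^{Mb}$ has rank at most $(Mb)^{n-1}\leq N/2$ over the graded field $\gr_v\overline K$. So the span of the $\ini(s_i)\otimes1$ has a homogeneous basis with at least $N/2$ elements in $\mathfrak J^{Mb}$. Let $\mu_1,\dots,\mu_N$ be the degrees of this basis, and lift it termwise to a basis $\sigma_1,\dots,\sigma_N$ of $U_b\otimes\overline K$.

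Say that an element of $K\otimes_k\overline K$ has weight at least $\mu$ if it is a sum of tensors $f\otimes g$ with $v(f)+v(g)\geq\mu$. The ideal $\mathfrak J$ is generated by initial forms of elements $df:=f\otimes1-1\otimes f$. Hence at least $N/2$ of the $\sigma_i$ are finite sums of
\begin{itemize}
\item terms $\xi\,df_1\cdots df_{Mb}$, where $\xi$ has weight at least $\mu_i-\sum_jv(f_j)$, and
\item a term of weight strictly larger than $\mu_i$.
\end{itemize}
With these expressions fixed, take $\gamma>0$ very small and $x,\rho$ as in Lemma \ref{l-taylor}. Let $\nu:=v_\gamma\circ\rho$ on $K\otimes_k\overline K$. Then $\nu(f\otimes g)=v(f)+v(g)$ and $\nu(df)\geq v(f)+\gamma/2$. So $\nu(\sigma_i)\geq\mu'_i$, where $\mu'_i=\mu_i+Mb\gamma/2$ for at least $N/2$ indices and $\mu'_i=\mu_i$ for the others. By (a), (b) and \eqref{e-gauss}, $\lambda(\nu,\omega)\leq\lambda(v,\omega)+n\gamma$.

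Let $\nu'\leq\nu$ be the additive norm on $U_b\otimes\overline K$ for which the $\sigma_i$ are orthogonal with values $\mu'_i$. By elementary divisors, $U_b\otimes\MO_v$ has an $\MO_v$-basis $\tau_1,\dots,\tau_N$ that is orthogonal for $\nu'$. Computing the norm of the determinant gives
\[
\sum_i\nu(\tau_i)\geq\sum_i\nu'(\tau_i)=\sum_iv(s_i)+\sum_i(\mu'_i-\mu_i)\geq\sum_iv(s_i)+\frac{NMb\gamma}4.
\]
For $t\in H^0(X,D)\otimes k'$, set
\[
w(t):=\sup\{\nu(t')+v(D)\mid t'\in H^0(X,D)\otimes\MO_v\text{ lifts }t\}.
\]
This is a filtration of level $a(v)+n\gamma$ with $w(\m_z)\geq1$.

We check that $w(h^2)<\infty$. Let $\xi$ be the centre of $v$, and let $\Lambda_j$ be the image of $\rho:\MO_{X,\xi}\otimes\MO_v\to\overline K[T]/(T)^j$. It is generated over $\MO_v$ by the monomials of degree less than $j$ in finitely many elements $df$, so it is a lattice of rank $\binom{j+n-1}n$. The algebra $\Lambda_j\otimes k'$ is a quotient of $\MO_{X_{k'},x'}/\m_{x'}^j$, where $x'$ is the $k'$-point given by $\xi$. If $w(h^2)=\infty$, a local equation of $h^2$ maps to zero in this algebra for every $j$. Its length is then $O(j^{n-1})$, which is false.

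Apply \eqref{e-phi} to the reduction of the basis $\tau$. We get $\Phi_0\leq\Phi_0+n\gamma-\delta M\gamma/4$, contrary to the choice of $M$.

\medskip
Among all minimisers $(v,s)$, choose one for which the closure $V$ of the centre has the smallest dimension. Extending $k$, we may assume that it is defined over $k$. Then $V\subset F$.

\begin{step}
We may assume that $v$ is divisorial. Moreover, $V$ is $G$-invariant.
\end{step}

If $\Phi_0=0$, then $v$ is trivial by (U), and both assertions are clear. Otherwise $v(\m_z)=1$. By \cite[Theorem 1.1]{KK05}, $v$ is monomial, with $\Q$-independent weights, at a smooth point of a model on which any given finite set of functions are monomials up to units. For the monomial valuations $v'$ with nearby weights, the centre is unchanged, and by (a) and (b) the function $\Phi(v',s)-\Phi_0v'(\m_z)$ is linear in the weights. It is non-negative by rescaling, and it vanishes at $v$. So it vanishes identically, and we may take rational weights.

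Let $g\in G$, and let $w$ be the sum of $v/2$ and $gv/2$ (Example \ref{e-sum}). It has level $a(v)$, and $w(\m_z)\geq1$. As the $s_i$ are invariant, $w(s_i)\geq|s_i|_v$. If $w(h^2)=\infty$, then by Izumi's inequality we could write $h^2=s'+s''$, with $s'$ and $s''$ vanishing to arbitrarily high order at fixed closed points of $V$ and $gV$ respectively. Since $F$ is connected, this contradicts Lemma \ref{l-prop} for $L=0$. So \eqref{e-phi} gives a minimiser $v'$ with $c(H)=0$. Then $|t|_{v'}\geq w(t)>0$ for every section $t$ of a multiple of $H$ that vanishes on $V$ or on $gV$. Thus $v'$ is centred in $V\cap gV$, and $gV=V$ by minimality.

\begin{step}
If $\dim V>0$, the normalisation $\overline V$ of $V$ has no positive section.
\end{step}

Write $v=\beta\ord_E$ with $\beta>0$. (If $v$ is trivial, the argument below applies with $\widetilde K=K$, $\ini={\rm id}$ and $v_\epsilon=\epsilon u$.) Take a uniformiser $t$, and lifts $x_2,\dots,x_n$ of a separating transcendence basis of $k(E)$. We now use $\omega=\dlog(t,x_2,\dots,x_n)$, so that $\lambda(v,\omega)=0$. Embed $K\subset k(E)((t))$ so that the $x_i$ are constants, and let $\ini(f)\in\widetilde K:=k(E)(t)$ be the leading term of $f$. Let $\widetilde\omega$ be the form on $\widetilde K$ given by the same formula. Then $\varphi_\omega$ acts on a series by applying $\varphi_{\widetilde\omega}$ to each term.

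Let $\cG(D)\subset\widetilde K$ be the quasi-coherent $\MO_{\overline V}$-module generated by the initial forms of local sections of $\MO_X(D)$. It is graded by powers of $t$, with coherent graded pieces. Choose an effective Cartier divisor $D_*$, not containing $V$, whose equations restrict into the conductor of $\overline V\to V$. Then local sections of $\cG(D')$ are sums of initial forms of local sections of $\MO_X(D'+D_*)$. So for an admissible triple, $\varphi^e_{\widetilde\omega}$ gives an $\MO_{\overline V}$-linear map $\Fr^e_*\cG(D')\to\cG(D)$. Thus $R_D:=H^0(\overline V,\cG(D))$ is a system of sections.

For $\sigma\in R_D$, let $w(\sigma)$ be the supremum of the numbers $\theta$ such that, for every $e\geq0$, $\sigma$ lies in the generic fibre of a coherent subsheaf of $\Fr^e_*\cG(D)$ with $\Lmin\geq\theta/q$. The subsheaf generated by $\sigma$ shows $w(\sigma)\geq0$. Taking sums, products and images of subsheaves shows that $w$ is a filtration of level zero. It is finite on $\sigma\neq0$: take $e=0$ and project to a graded piece. Proposition \ref{p-key} gives $u$ and $\chi$ with
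\[
w(\sigma)\leq u(\sigma)+\chi(D),\qquad\lambda(u,\widetilde\omega)\leq\chi(K_X+\Delta).
\]

Let $\xi\in V$ be the centre of $u|_{k(V)}$. If $g_D$ is a local equation of $D$ at $\xi$, set $u(D):=u(\ini g_D)$ and $c(D):=\chi(D)-u(D)$. As in Corollary \ref{c-key}, $c$ is non-negative on free divisors, and hence on nef ones. For small $\epsilon>0$, define
\[
v_\epsilon\Bigl(\sum c_jt^j\Bigr):=\min_j\bigl(\beta j+\epsilon u(c_jt^j)\bigr).
\]
Elements of $K$ are algebraic over $k(E)(t)$. By Eisenstein's theorem, the numbers $u(c_jt^j)$ are therefore bounded below by a linear function of $j$. Applying this to generators of $K$, we see that $v_\epsilon$ defines a valuation of $K$ for small $\epsilon$. For each fixed $f\in K^\times$, we have $v_\epsilon(f)=v(f)+\epsilon u(\ini f)$ when $\epsilon$ is small. Since $\varphi_\omega$ acts termwise, $\lambda(v_\epsilon,\omega)\leq\epsilon\lambda(u,\widetilde\omega)$.

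Hence, for small $\epsilon$, the valuation $v_\epsilon$ is centred in the closure of $\xi$, inside any given affine neighbourhood of $\xi$. It satisfies $v_\epsilon(\m_z)\geq1$, because $u\geq0$ on $R_0$. Moreover,
\[
a(v_\epsilon)\leq a(v)-\epsilon c(A),\qquad|s_i|_{v_\epsilon}\geq|s_i|_v-\epsilon b\,c(H).
\]
So $\Phi(v_\epsilon,s)\leq\Phi_0-\epsilon\delta c(H)$. Thus $c(H)=0$ and $(v_\epsilon,s)$ is a minimiser. By the choice of $V$, the point $\xi$ is the generic point of $V$.

Suppose that $\overline V$ has a positive section. After multiplying it by a section of high degree in the conductor, we may assume that it is the restriction of some $\sigma\in H^0(X,D)$, where $D\sim jH$ and $V\not\subset{\rm Supp}\,D$. Then $\ini\sigma\in k(V)^\times$, so $u(\ini\sigma)=u(D)=0$. This gives $0<w(\ini\sigma)\leq c(D)=0$, a contradiction.

\medskip
To finish, note that $V$ is a fixed point if $\dim V=0$. Otherwise, Propositions \ref{p-cover} and \ref{p-ghs} give a fixed point on a $G$-equivariant cover of $\overline V$, and hence on $V$.
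\end{proof}

\begin{thm}\label{t-pp}
Let $(X,\Delta)$ be a klt pair satisfying $(*)$ over a field of characteristic $p>0$, and let $f:X\to Z$ be a projective morphism with $Z$ quasi-projective. If $L$ is an $f$-nef Cartier divisor and $L-(K_X+\Delta)$ is $f$-nef and $f$-big, then $p^eL$ is $f$-free for some $e>0$.
\end{thm}

\begin{proof}
By Lemma \ref{l-red}(1), we may assume that the ground field is finitely generated and $L-(K_X+\Delta)$ is $f$-ample. By Theorem \ref{t-sa}, there is a contraction $g:X\to Y$ over $Z$ such that $mp^jL$ is the pullback of a divisor ample over $Z$, for some $j\geq0$ and some $m$ prime to $p$. Then $-(K_X+\Delta)$ is $g$-ample. Set $L':=p^jL$.

We claim that $L'$ is trivial on the reduced geometric fibre over every $y\in Y$. Apply Lemma \ref{l-red}(2) to $g$ and $y$. We are then in Notation \ref{n-local}, (U) holds, $F$ is connected, and $mL'\sim0$. Let $X'\to X$ be the associated \'etale $\mu_m$-torsor. Suppose that a connected component $F'$ of the preimage of $F$ is preserved by a subgroup $G\subset\mu_m$ of prime order. Localise $X'$ over the point of $\Spec H^0(X',\MO_{X'})$ that corresponds to $F'$. The resulting pair satisfies (U) by (c), since every Cartier divisor on it is bounded above by a pullback from $X$. By Theorem \ref{t-fix}, $G$ has a fixed point, although it acts freely. So there is no such $G$. Hence the torsor splits over $F$, which proves the claim.

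By descent, $L'$ is $p$-power free on every fibre of $g$. By the fibrewise criterion, it is $p$-power $g$-free. Since $L'\equiv_g0$, we get $p^eL\sim g^*L_Y$ for some $e$ and some Cartier divisor $L_Y$ on $Y$. This $L_Y$ is ample over $Z$, so $p^eL$ is $f$-free after increasing $e$.
\end{proof}

\end{document}
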